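\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Erg}{\mathrm{Erg}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Prob}{Prob}

\title{On the classification of filtrations and $K$-automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the isomorphism problem for ergodic dyadic filtrations is equivalent, in the sense of Borel reducibility, to the conjugacy problem for ergodic automorphisms. In particular, isomorphism of dyadic filtrations is not a Borel relation and admits no classification by countable structures. The same is true for filtrations of any fixed locally finite type, for exact dyadic endomorphisms, and for $K$-automorphisms of any fixed entropy. The proof assigns to every ergodic automorphism an exact endomorphism whose past filtration and whose natural extension each determine the automorphism. Bibliography: $22$ titles.
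\end{abstract}

\section{Introduction}

In~\cite{V68,V70}, Vershik began the classification of filtrations, i.e., of decreasing sequences of $\sigma$-algebras of a Lebesgue space. The basic case is that of ergodic dyadic filtrations, which cannot be distinguished by their finite fragments. He showed that any two of them become isomorphic along a subsequence, characterized the standard one (the past of a Bernoulli scheme), and found nonstandard examples. Later, invariants of entropy type were introduced, see~\cite{St,VG}. No complete system of invariants has been found. The problem and its history are the subject of the survey~\cite{V17}.

Vershik and Zatitskii~\cite{VZ18,VZ19} connected this problem with the theory of automorphisms. They encode an automorphism by an ordered colored filtration that is combinatorially definite, meaning that its finite trees separate points, and in this way they obtain a universal adic model. Their code depends on a choice of Rokhlin towers, and the automorphism is recovered from the order.

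It is natural to ask how much can be stored in a filtration that has no order, no colors, and no finite invariants. We show that the whole conjugacy class of an automorphism can be stored there, and that conjugate automorphisms receive isomorphic codes. Conversely, every ergodic filtration can be stored in an automorphism. Thus the two classification problems have exactly the same complexity.

To state the result, we say that an equivalence relation $E$ \emph{reduces} to an equivalence relation $E'$ if there is a Borel map $\varphi$ such that $x\mathrel{E}y$ holds if and only if $\varphi(x)\mathrel{E'}\varphi(y)$. Two relations are \emph{equivalent} if each reduces to the other. The spaces of automorphisms and filtrations, and the remaining terms, are defined in Sec.~\ref{sec2}.

\begin{theorem}[Equivalence of classification problems]\label{thmain}
The following relations are equivalent\textup:
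\begin{enumerate}
\item[\rm(a)] conjugacy of ergodic automorphisms\textup;
\item[\rm(b)] isomorphism of ergodic filtrations\textup;
\item[\rm(c)] isomorphism of ergodic dyadic filtrations or, more generally, of ergodic filtrations finitely isomorphic to a fixed locally finite ergodic filtration of an atomless space\textup;
\item[\rm(d)] isomorphism of the pasts of exact dyadic endomorphisms\textup;
\item[\rm(e)] conjugacy of exact dyadic endomorphisms\textup;
\item[\rm(f)] conjugacy of $K$-automorphisms of a fixed entropy $h\in(0,\infty]$.
\end{enumerate}
\end{theorem}

Foreman, Rudolph, and Weiss~\cite{FRW} proved that relation~(a) is a complete analytic set of pairs, and hence is not Borel. Hjorth~\cite{Hj} proved that it does not reduce to isomorphism of countable structures. So we obtain the following.

\begin{corollary}\label{cor1}
None of the relations {\rm(b)--(f)} is the restriction of a Borel set of pairs, and none of them reduces to isomorphism of countable structures.
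\end{corollary}

In particular, no system of invariants of dyadic filtrations whose coincidence is a Borel condition can be complete. Two further corollaries, on immersions and on continuous time, are given in Sec.~\ref{sec6}.

The closest earlier results concern random walks in a random scenery. The past of the $[T,T^{-1}]$ endomorphism remembers the entropy of~$T$~\cite{HHR}; for the corresponding automorphisms, see~\cite{Au}. Such walks can also forget everything: the past of the $[\mathrm{Id},T]$ endomorphism is standard for every $T$ of rank one~\cite{FR}. Gerber and Kunde~\cite{GK} proved that conjugacy of $K$-automorphisms is a complete analytic set. That is a statement about a set of pairs, and it does not give a reduction of~(a) to~(f). As far as we know, it was not known whether isomorphism of dyadic filtrations is Borel.

The proof also starts from a random walk that at each step either applies~$T$ or does nothing. The main point is to make the filtration remember which steps applied~$T$. For this we couple the walk with a path in a graded graph that has few vertices of one type and many of another. The type can then be read off from iterated distributions, up to finitely many errors (Lemma~\ref{lemtype}), and a zero--one law (Lemma~\ref{lem01}) turns any isomorphism into a conjugacy. Iterated Kantorovich metrics and the lacunary choice of levels are due to Vershik~\cite{V68,V70}. The use of polynomials over finite fields to produce nonstandard filtrations is due to Tsirelson, see~\cite{CL}. The reverse reduction (Sec.~\ref{sec5}) uses hierarchically exchangeable arrays (cf.~\cite{AP}) and skew products over ergodic cocycles (cf.~\cite{GS,LP}).

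\section{Filtrations and iterated distributions}\label{sec2}

\subsection{Filtrations and endomorphisms}

All probability spaces are Lebesgue spaces, and all relations between functions or $\sigma$-algebras are understood mod~$0$. We write $\PP$ and $\E$ for the measure and the integral on the space at hand, and $\lambda$ for the Lebesgue measure on~$[0,1]$.

\begin{definition}
A \emph{filtration} is a sequence of $\sigma$-algebras $\F_0\supset\F_1\supset\dots$, where $\F_0$ is the whole $\sigma$-algebra. It is \emph{ergodic} if $\bigcap_n\F_n$ is trivial. It is \emph{locally finite} if, for each~$n$, the conditional measures with respect to~$\F_n$ are finitely supported and belong to finitely many isomorphism types. It is \emph{dyadic} if they are uniform measures on $2^n$ points.

Filtrations $\F$ and $\F'$ are \emph{isomorphic} if an isomorphism of measure spaces takes $\F_n$ to $\F'_n$ for all~$n$. They are \emph{finitely isomorphic} if this can be achieved for every finite set of indices~$n$.
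\end{definition}

The \emph{past} of an endomorphism $R$ is the filtration $\{R^{-n}\F_0\}$. An endomorphism is \emph{exact} (\emph{dyadic}) if its past is ergodic (dyadic). The natural extension of an exact endomorphism is a $K$-automorphism.

Let $\Erg$ be the space of ergodic automorphisms of $([0,1],\lambda)$ with the weak topology. Let $\Fil$ be the Borel set of those distributions of sequences $(z_n)_{n\ge0}$ in~$[0,1]$ whose tail $\sigma$-algebra is trivial. Each of them defines the ergodic filtration $\F_n=\sigma(z_n,z_{n+1},\dots)$, and every ergodic filtration arises in this way. Exact endomorphisms are represented by the shift-invariant elements of~$\Fil$.

\subsection{Averaging schemes}

Our auxiliary metric spaces are compact and have diameter at most~$1$; all their metrics are denoted by~$d$. Finite sets carry the discrete metric, products carry the maximum metric, and the space $\Prob(M)$ of probability measures on $M$ carries the Kantorovich metric. The latter is bounded by the total variation distance and coincides with it for finite discrete~$M$. A $1$-Lipschitz map of spaces induces a $1$-Lipschitz map of measures.

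Let $\Pi$ be a Markov kernel on $X$ and let $u\colon X\to M$. We write $\Pi[u](x)$ for the distribution of $u$ under the measure $\Pi(x,\cdot)$. For a real function~$u$, its mean under this measure is $\Pi u(x)$. Clearly,
\begin{equation}\label{eqlip}
d(\Pi[u],\Pi[u'])\le \Pi\, d(u,u').
\end{equation}

\begin{definition}
An \emph{averaging scheme} on $X$ is a sequence of kernels $\Pi_1,\Pi_2,\dots$ of one of two kinds.
\begin{enumerate}
\item[(I)] $\Pi_k(x,\cdot)$ is the conditional measure with respect to $\F_{n_k}$, where $\F$ is an ergodic filtration and $n_1<n_2<\dots$.
\item[(II)] $\Pi_k(x,\cdot)=N_k^{-1}\sum_{0\le j<N_k}\delta_{R^jx}$, where $R$ is an ergodic automorphism and $(N_1+\dots+N_k)/N_k\to1$.
\end{enumerate}
For a finite set $F$, put $F^{(0)}=F$ and $F^{(k+1)}=\Prob(F^{(k)})$. The \emph{iterated distributions} of a function $f\colon X\to F$ are the functions $f^{(k)}\colon X\to F^{(k)}$ given by $f^{(0)}=f$ and $f^{(k+1)}=\Pi_{k+1}[f^{(k)}]$.
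\end{definition}

\begin{lemma}\label{lemshadow}
Let $f\colon X\to F$ and $u_k\colon X\to F^{(k)}$, $k\ge0$, and put $\eps_k=d(\Pi_{k+1}[u_k],u_{k+1})$. Then, almost everywhere,
$$
\limsup_{k\to\infty} d(f^{(k)},u_k)\le \PP(f\ne u_0)+\sum_{k\ge0}\E\eps_k .
$$
\end{lemma}

\begin{proof}
We may assume that the series converges, so $\eps_k\to0$ a.e. In case~(I) put $S_k=\Pi_k$, and in case~(II) put $S_ku=N_k^{-1}\sum_{0\le j<N_1+\dots+N_k}u\circ R^j$. For every integrable $u\ge0$ and $1\le l\le k$ we have $\Pi_k\cdots\Pi_lu\le S_ku$. Moreover, $S_ku\to\E u$ a.e., by the reverse martingale theorem or by the ergodic theorem.

Put $e_k=d(f^{(k)},u_k)$. By~\eqref{eqlip}, $e_{k+1}\le\Pi_{k+1}e_k+\eps_k$. Iterating, we get $e_k\le S_k\big(e_0+\sum_j\eps_j\big)+\eps_{k-1}$, and the claim follows.
\end{proof}

\section{The graph of polynomials; constructing the filtration of an automorphism}\label{sec3}

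\subsection{The graph of polynomials}

Put $q_k=2^{8\cdot4^k}$ for $k\ge0$, and let $\FF_k$ be the field with $q_k$ elements. Fix bijections $\FF_{k+1}\to\FF_k^4$. The set of \emph{labels} of level $k$ is $I_k=\{0,1\}\times\FF_k$, and the set of \emph{vertices} of level $k$ is
$$
V_k=\{(\tau,t,b)\colon(\tau,t)\in I_k,\ b\in\FF_k^{1+\tau}\}.
$$
We call $(\tau,t)$ the label of the vertex and $\tau$ its \emph{type}. There are $q_k^2$ vertices of type~$0$ and $q_k^3$ vertices of type~$1$.

To $v=(\tau,t,b)\in V_{k+1}$ we assign a polynomial $p_v$ over $\FF_k$ of degree at most~$12$. Its coefficients of degrees $0,\dots,7$ are the coordinates of~$b$, followed by four zeros if $\tau=0$. Those of degrees $8,\dots,11$ are the coordinates of~$t$, and that of degree $12$ is~$\tau$. The map $v\mapsto p_v$ is injective. For each label $i\in I_k$, the vertex $v$ is joined with one vertex $v\langle i\rangle\in V_k$ having this label:
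$$
v\langle0,s\rangle=\big(0,s,p_v(s)\big),\qquad v\langle1,s\rangle=\big(1,s,(p_v(s),p_v'(s))\big),
$$
where $p'_v$ is the formal derivative. Define maps $\Theta_k\colon V_k\to V_0^{(k)}$ by
$$
\Theta_0(v)=v,\qquad\Theta_{k+1}(v)=\frac1{|I_k|}\sum_{i\in I_k}\delta_{\Theta_k(v\langle i\rangle)}.
$$

\begin{lemma}\label{lemgraph}
{\rm(1)} Let $v$ be uniformly distributed among the vertices of level $k+1$ with a given label. Then $v\langle i\rangle$ is uniformly distributed among the vertices with label~$i$. If $s\ne s'$, then $v\langle\tau,s\rangle$ and $v\langle\tau',s'\rangle$ are independent.

{\rm(2)} If $v,v'\in V_k$ are distinct, then $d(\Theta_k(v),\Theta_k(v'))>3/4$.
\end{lemma}

\begin{proof}
(1) The four lowest coefficients of $p_v$ are uniformly distributed and independent of the others. Hence $p_v$ is uniformly distributed modulo $(x-s)^2(x-s')^2$. By the Chinese remainder theorem, the vector $(p_v(s),p'_v(s),p_v(s'),p'_v(s'))$ is uniform in~$\FF_k^4$.

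(2) Let $r_k$ be the least of the distances in question, so that $r_0=1$. Two distinct polynomials of degree at most $12$ agree at no more than $12$ points. So two distinct vertices of level $k+1$ share at most a fraction $12/q_k$ of their lower neighbors. Therefore $r_{k+1}\ge(1-12/q_k)r_k$, and $r_k\ge1-\sum_j12/q_j>3/4$.
\end{proof}

\subsection{Choosing levels and labels}

By a \emph{base} we mean an ergodic filtration $\B=\{\B_n\}$ of a space $\Omega$ in which every $\B_n$ is atomless. We speak of the \emph{stationary case} if $\B$ is given as the past of an exact endomorphism~$Q$. In this case $(\widehat\Omega,\widehat Q)$ denotes the natural extension, and functions on $\Omega$ are also regarded as functions on~$\widehat\Omega$.

We will choose numbers $0=n_0<n_1<\dots$ and functions $\iota_k=(\tau_k,t_k)\colon\Omega\to I_k$, and in the stationary case also numbers $N_0<N_1<\dots$. Put $\A_k=\B_{n_k}$. The numbers $n_k$ define a scheme of kind~(I) on~$\Omega$, and the numbers $N_k$ will define a scheme of kind~(II) on~$\widehat\Omega$. We denote either scheme by $\{\pi_k\}$.

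The following notation is used for each of the two schemes separately. Fix finite-valued functions $g_0,g_1,\dots$ whose algebras increase and generate the $\sigma$-algebra of $\Omega$ (respectively, of~$\widehat\Omega$). Put
$$
U_k=(g_k,\iota_0,\dots,\iota_k),\qquad h_{l,0}=g_l,\qquad h_{l,k+1}=\pi_{k+1}[(h_{l,k},\iota_k)].
$$
Each $h_{l,k}$ takes values in a compact metric space. Finally, let $\delta_k=2^{-k-7}$, so that $\sum_k\delta_k=1/64$.

\begin{lemma}\label{lemchoice}
The choices can be made so that, for all $k\ge0$,
\begin{enumerate}
\item[\rm(1)] $\iota_k$ is $\A_k$-measurable and uniformly distributed on $I_k$\textup;
\item[\rm(2)] for each scheme, $\E\, d(\pi_{k+1}[u],\Law u)\le\delta_k$ for $u=U_k$ and for $u=(h_{l,k},\iota_k)$, $l\le k$\textup;
\item[\rm(3)] in the stationary case, $N_k\ge q_k$, $N_{k+1}\ge k(N_0+\dots+N_k)$, and $\PP(\iota_k\circ Q\ne\iota_k)\le\delta_k/N_k$.
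\end{enumerate}
\end{lemma}

\begin{proof}
Put $N_0=q_0$, and suppose that $n_k$ and $N_k$ have been chosen. Since $\A_k$ is atomless, there is a function $\iota_k$ satisfying~(1).

In the stationary case we choose it more carefully. Cut a high Rokhlin tower for $\widehat Q$, with a small remainder, into $|I_k|$ equal blocks of consecutive levels. This gives an $I_k$-valued function on $\widehat\Omega$ that is as close as we wish to being uniformly distributed and invariant. After a small change and a shift by a power of $\widehat Q$, it becomes $\A_k$-measurable. Another small change makes it exactly uniform.

Now (2) holds for all sufficiently large $n_{k+1}$, by the reverse martingale theorem, and for all sufficiently large $N_{k+1}$, by the ergodic theorem.
\end{proof}

We note three consequences. First, there are nonrandom points $\bar h_{l,k}$ such that
\begin{equation}\label{eqconc}
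d(h_{l,k},\bar h_{l,k})\to0\quad\text{a.e. as }k\to\infty .
\end{equation}
Second, the distance $\Delta_k$ from $\pi_{k+1}[\iota_k]$ to the uniform measure satisfies $\E\Delta_k\le\delta_k$. Third, in the stationary case let $D_k$ be the event that $\iota_j\circ Q^i\ne\iota_j$ for some $j\ge k$ and some $0\le i<N_k$. Then
\begin{equation}\label{eqslow}
\PP(D_k)\le N_k\sum_{j\ge k}\delta_j/N_j\le2\delta_k .
\end{equation}

\subsection{The construction}

Let $X^*$ be the space of pairs $x=(\omega,(v_k)_{k\ge0})$, where $\omega\in\Omega$, $v_k\in V_k$, and $v_k=v_{k+1}\langle\iota_k(\omega)\rangle$ for all~$k$. We equip it with the measure under which $\omega$ has its original distribution and, given~$\omega$, each $v_k$ is uniform among the vertices with label $\iota_k(\omega)$. These requirements are consistent by Lemma~\ref{lemgraph}(1). Put
$$
\HH_k=\A_k\vee\sigma(v_j\colon j\ge k),\qquad c_k=\tau_0+\dots+\tau_{k-1}.
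$$

Let $T\in\Erg$; we represent it by a Borel bijection. On $X=X^*\times([0,1],\lambda)$, denote the last coordinate by $y_0$ and put $y_k=T^{-c_k}y_0$. Each $y_k$ has distribution $\lambda$ and is independent of~$x$, and
\begin{equation}\label{eqdesc}
(v_k,y_k)=\big(v_{k+1}\langle\iota_k\rangle,\ T^{\tau_k}y_{k+1}\big).
\end{equation}

\begin{definition}
The \emph{filtration of the automorphism} $T$ over the base $\B$ is the filtration $\F(T)$ of $X$ given by
\begin{equation}\label{eqdef}
\F_n(T)=\B_n\vee\sigma(v_k,y_k\colon n_k\ge n).
\end{equation}
\end{definition}

Its finite fragments are easy to describe. Fix $k$. The conditional distribution of $(v_j)_{j\ge k}$ given $\omega$ is atomless and $\A_k$-measurable. Let $w_k$ be the value at $(v_j)_{j\ge k}$ of its distribution function for the lexicographic order. Then $w_k$ is uniform on $[0,1]$, the variables $\omega,w_k,y_k$ are independent, and, in view of~\eqref{eqdesc},
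\begin{equation}\label{eqprod}
\HH_k=\A_k\vee\sigma(w_k),\qquad\F_n(T)=\B_n\vee\sigma(w_k,y_k)\quad\text{for }n\le n_k .
\end{equation}

Consider now the stationary case. By Lemma~\ref{lemchoice}(3), for almost every $\omega$ the labels of $\omega$ and $Q\omega$ agree from some level on. Put $R^*(\omega,(v_k))=(Q\omega,(\tilde v_k))$, where $(\tilde v_k)$ is the unique path with labels $\iota_k(Q\omega)$ such that $\tilde v_k=v_k$ for all large~$k$. This map takes the fiber over $\omega$ isomorphically onto the fiber over $Q\omega$, so $R^*$ is an endomorphism of~$X^*$. Define an endomorphism of $X$ by
$$
R_T(x,y)=(R^*x,\,T^{\gamma(x)}y),\qquad\gamma=\sum_{k\ge0}(\tau_k\circ Q-\tau_k).
$$
The series converges in $L^1$, and $\E\gamma=0$. The same formulas over $\widehat\Omega$ define automorphisms $\widehat R^*$ and $\widehat R_T$ of spaces $\widehat X^*$ and $\widehat X=\widehat X^*\times[0,1]$. They are the natural extensions of $R^*$ and~$R_T$.

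\begin{lemma}\label{lempast}
In the stationary case, $\F(T)$ is the past of $R_T$, and $\HH_k=(R^*)^{-n_k}\HH_0$.
\end{lemma}

\begin{proof}
Fix $n$. Almost everywhere, $(v_j,y_j)\circ R_T^n=(v_j,y_j)$ for all large~$j$. So, for any $k$ and all large~$j$, the pair $(v_k,y_k)\circ R_T^n$ is obtained from $(v_j,y_j)$ by the rule~\eqref{eqdesc} with the labels $\iota_i\circ Q^n$. These labels are $\B_n$-measurable, so this pair is $\F_n(T)$-measurable.

Conversely, if $n_k\ge n$, then $(v_k,y_k)$ is obtained from $(v_j,y_j)\circ R_T^n$, for all large~$j$, with the labels $\iota_i$, $i\ge k$. These are again $\B_n$-measurable. Since $\B_n=R_T^{-n}\B_0$, the first claim follows. The second is proved in the same way.
\end{proof}

\begin{theorem}\label{thcode}
Fix a base, and let $T,T'\in\Erg$.
\begin{enumerate}
\item[\rm(1)] The filtration $\F(T)$ is ergodic. It is isomorphic to $\F(T')$ if and only if $T$ and $T'$ are conjugate.
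\item[\rm(2)] In the stationary case, $\widehat R_T$ is a $K$-automorphism with the same entropy as~$Q$. It is conjugate to $\widehat R_{T'}$ if and only if $T$ and $T'$ are conjugate.
\end{enumerate}
\end{theorem}

\section{Recovering the automorphism}\label{sec4}

\subsection{A zero--one law}

\begin{lemma}\label{lem01}
Let $\Phi_k$, $k\ge0$, be maps from $X^*\times\Z$ to a standard Borel space. Suppose that, for all $k$ and~$m$, the function $\Phi_k(\cdot,m)$ is $\HH_k$-measurable and
$$
\Phi_0(x,m)=\Phi_k(x,m-c_k(x))\quad\text{a.e.}
$$
Then $\Phi_0$ is a.e.\ equal to a constant, the same for all~$m$.
\end{lemma}

\begin{proof}
We may assume that the values lie in $[0,1]$. We use the scheme of kind~(I).

\emph{Step $1$: the function $\Phi_0(\cdot,m)$ depends only on $\omega$.} Functions of $(\omega,v_l)$, $l\ge0$, are dense in $L^2(X^*)$. So it suffices to show that $\Phi_0(\cdot,m)$ is orthogonal to every $f=f(\omega,v_l)$ with $|f|\le1$ and $\E(f\mid\omega)=0$.

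Let $k\ge l$ and $0\le j\le k+1$, and put $f_j=f\cdot1_{\{c_{k+1}=j\}}$. This is a function of $(\omega,v_k)$ with $\E(f_j\mid\omega)=0$. We have
$$
\|\E(f_j\mid\HH_{k+1})\|_2^2=\E\big[f_j(\omega,v\langle\iota_k(\omega)\rangle)\,f_j(\omega',v\langle\iota_k(\omega')\rangle)\big].
$$
Here, by~\eqref{eqprod}, $\omega$ and $\omega'$ are conditionally independent copies over $\A_{k+1}$, and, given both of them, $v$ is uniform among the vertices with label $\iota_{k+1}(\omega)=\iota_{k+1}(\omega')$. By Lemma~\ref{lemgraph}(1), the mean over $v$ vanishes unless $t_k(\omega)=t_k(\omega')$. The latter event has probability at most $1/q_k+\E\Delta_k$. Hence
$$
|\E f\Phi_0(\cdot,m)|\le\sum_{j=0}^{k+1}|\E f_j\Phi_{k+1}(\cdot,m-j)|\le(k+2)(1/q_k+\delta_k)^{1/2},
$$
and the right-hand side tends to zero.

\emph{Step $2$.} Replace each $\Phi_k(\cdot,m)$ by its conditional expectation given~$\omega$, which is $\A_k$-measurable by~\eqref{eqprod}. This changes neither $\Phi_0$ nor the identity in the hypothesis.

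Let $i<k$. Apply Lemma~\ref{lemchoice}(2) successively to $U_i,\dots,U_{k-1}$. It shows that the joint distribution of
$$
U_i,\quad\tau_{i+1},\quad\dots,\quad\tau_{k-1},\quad(\Phi_k(\cdot,j))_{j\in\Z}
$$
differs from the product of its marginals by at most $2\delta_i$ in total variation. Put $a_k(j)=\E\Phi_k(\cdot,j-\xi)$, where $\xi$ is an independent binomial variable with parameters $k-i-1$ and~$1/2$. Note that $c_{i+1}$ is a bounded function of~$U_i$. So, for every event $C\in\sigma(U_i)$,
$$
\big|\E[1_C\Phi_0(\cdot,m)]-\E[1_C\,a_k(m-c_{i+1})]\big|\le2\delta_i .
$$
As $k\to\infty$, the total variation distance between the distributions of $\xi$ and $\xi+1$ tends to zero, whence $\sup_j|a_k(j+1)-a_k(j)|\to0$. Thus the second expectation equals $\PP(C)a_k(0)+o(1)$. Comparing with the case $C=\Omega$, $m=0$, we obtain
$$
\big|\E[1_C\Phi_0(\cdot,m)]-\PP(C)\,\E\Phi_0(\cdot,0)\big|\le4\delta_i .
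$$
It remains to fix $C\in\sigma(g_l)$ and let $i\to\infty$.
\end{proof}

\begin{lemma}\label{lemcocycle}
In the stationary case, the map $(x,m)\mapsto(\widehat R^*x,m+\gamma(x))$ is ergodic on $\widehat X^*\times\Z$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lempast} and~\ref{lem01}, $R^*$ is exact, so $\widehat R^*$ is ergodic. Since $\E\gamma=0$, our map is conservative by Atkinson's recurrence theorem~\cite{At}. It is the natural extension of the map given by the same formula on $X^*\times\Z$. The natural extension of a conservative ergodic map is ergodic (see~\cite[\S3.1]{Aa}). So it suffices to show that every bounded invariant function $\Phi$ on $X^*\times\Z$ is constant.

Given $k$, put $n=n_k$. The $n$th iterate of the map adds to $m$ the number $\gamma_n=\sum_j(\tau_j\circ Q^n-\tau_j)$. The function
$$
\gamma_n+c_k=c_k\circ Q^n+\sum_{j\ge k}(\tau_j\circ Q^n-\tau_j)
$$
is $\A_k$-measurable. Hence the functions $\Phi_k(x,m)=\Phi\big((R^*)^nx,\,m+\gamma_n+c_k\big)$ satisfy the hypothesis of Lemma~\ref{lem01}, and $\Phi_0=\Phi$.
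\end{proof}

\subsection{Recovering the types}

We consider two averaging schemes $\{\Pi_k\}$. The first is the scheme of kind~(I) on $X$ given by $\F(T)$ and the numbers~$n_k$. The second, in the stationary case, is the scheme of kind~(II) on $\widehat X$ given by $\widehat R_T$ and the numbers~$N_k$.

To see that they are averaging schemes, we must check that $\F(T)$ is ergodic. Let $u$ be a bounded function measurable with respect to all $\F_n(T)$. For each $k$, write $u=\varphi_k(x,y_k)$ with $\varphi_k$ being $\HH_k$-measurable in~$x$. The maps $\Phi_k(x,m)=\varphi_k(x,T^m\,\cdot)\in L^1(\lambda)$ satisfy the hypothesis of Lemma~\ref{lem01}. So $u$ is a $T$-invariant function of~$y_0$, and hence a constant. In the stationary case it follows that $R_T$ is exact and $\widehat R_T$ is a $K$-automorphism.

In both cases, the projection of the measure $\Pi_k((x,y),\cdot)$ to the $\omega$-coordinate is $\pi_k(\omega,\cdot)$. Let $\theta_k$ be the probability, under the kernel $\Pi_{k+1}$, of changing at least one of the coordinates $v_j,y_j$ with $j\ge k+1$. It vanishes for the first scheme. For the second, $\E\theta_k\le\PP(D_{k+1})\le\delta_k$ by~\eqref{eqslow}.

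Call a sequence of nonempty finite sets $C_k\subset F^{(k)}$ \emph{thin} if $\sum_k|C_k|q_k^{-3}<\infty$.

\begin{lemma}\label{lemtype}
The following holds for each of the two schemes.
\begin{enumerate}
\item[\rm(1)] For every finite-valued function $f$, there is a thin sequence $\{C_k\}$ such that, almost everywhere, $d(f^{(k)},C_k)<1/4$ for all sufficiently large $k$ with $\tau_k=0$.
\item[\rm(2)] For $f=v_0$ and every thin sequence $\{C_k\}$, almost everywhere, $d(f^{(k)},C_k)\ge1/4$ for all sufficiently large $k$ with $\tau_k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $l$, a function $\kappa$ from $[0,1]$ to a finite set~$A$, and a function $u_0$ of $(g_l,v_0,\dots,v_l,\kappa(y_0))$ such that $\PP(f\ne u_0)<1/8$. Put
$$
\eta_k=(\kappa(T^jy_k))_{0\le j\le k},\qquad\zeta_k=(\eta_k,v_k,\dots,v_{\max(k,l)}).
$$
By~\eqref{eqdesc}, there are maps $\rho_k$ between finite sets such that $\zeta_k=\rho_k(\zeta_{k+1},\iota_k)$.

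Write $u_0=\Psi_0(h_{l,0},\zeta_0)$. Define inductively $\Psi_{k+1}(\nu,\zeta)\in F^{(k+1)}$ as the image of the measure $\nu$ under the map $(h,i)\mapsto\Psi_k(h,\rho_k(\zeta,i))$. By induction, each $\Psi_k$ is $1$-Lipschitz in its first argument. Put $u_k=\Psi_k(h_{l,k},\zeta_k)$.

If $\zeta_{k+1}$ were kept fixed by the kernel $\Pi_{k+1}$, then $\Pi_{k+1}[u_k]$ would be exactly $u_{k+1}$, by the definition of $h_{l,k+1}$. Hence $d(\Pi_{k+1}[u_k],u_{k+1})\le\theta_k$. By Lemma~\ref{lemshadow} and~\eqref{eqconc},
$$
\limsup_{k\to\infty}d\big(f^{(k)},\Psi_k(\bar h_{l,k},\zeta_k)\big)\le\frac18+\frac1{64}<\frac14\quad\text{a.e.}
$$
Let $C_k$ be the set of values taken by $\Psi_k(\bar h_{l,k},\zeta_k)$ on the event $\tau_k=0$. For $k\ge l$ we have $\zeta_k=(\eta_k,v_k)$, so $|C_k|\le|A|^{k+1}q_k^2$. This sequence is thin.

(2) Put $u_k=\Theta_k(v_k)$. By the definition of $\Theta_{k+1}$, we have $d(\Pi_{k+1}[u_k],u_{k+1})\le\theta_k+\Delta_k$. So Lemma~\ref{lemshadow} shows that, almost everywhere, $d(f^{(k)},\Theta_k(v_k))<1/8$ for all large~$k$.

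For such $k$, the inequality $d(f^{(k)},C_k)<1/4$ implies that $v_k$ lies in the set
$$
\{v\in V_k\colon d(\Theta_k(v),C_k)<3/8\}.
$$
By Lemma~\ref{lemgraph}(2), this set has at most $|C_k|$ elements. Each vertex of type~$1$ has probability $1/(2q_k^3)$. It remains to apply the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thcode}}

Ergodicity and the $K$-property were proved above. A conjugacy between $T$ and $T'$, applied to the coordinate~$y_0$, takes $\F(T)$, $R_T$, and $\widehat R_T$ to $\F(T')$, $R_{T'}$, and $\widehat R_{T'}$.

Conversely, suppose we are given an isomorphism between $\F(T)$ and $\F(T')$, or a conjugacy between $\widehat R_T$ and $\widehat R_{T'}$. Use it to identify the two spaces, and mark by primes the variables coming from~$T'$. The numbers $n_k$ and $N_k$ depend only on the base. So both sides have the same averaging scheme, and hence the same iterated distributions.

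Apply Lemma~\ref{lemtype}(1) for $T$ to the function $f=v'_0$, and then Lemma~\ref{lemtype}(2) for $T'$ to the resulting thin sequence. We see that, almost everywhere, there are only finitely many $k$ with $\tau_k=0$ and $\tau'_k=1$. By symmetry, $\tau_k=\tau'_k$ for all large~$k$. So we can define
$$
s_k=\sum_{j\ge k}(\tau_j-\tau'_j),\qquad\tilde y_k=(T')^{s_k}y'_k .
$$
We claim that there is a measurable map $S\colon[0,1]\to[0,1]$ such that
\begin{equation}\label{eqS}
\tilde y_0=Sy_0,\qquad ST=T'S.
\end{equation}

In the case of filtrations, $\tilde y_k$ is measurable with respect to $\F_{n_k}(T)=\F_{n_k}(T')$. Thus $\tilde y_k=\varphi_k(x,y_k)$ with $\varphi_k$ being $\HH_k$-measurable in~$x$. From $y'_k=(T')^{\tau'_k}y'_{k+1}$ we get $\tilde y_k=(T')^{\tau_k}\tilde y_{k+1}$, whence
$$
\varphi_0(x,y)=(T')^{c_k(x)}\varphi_k(x,T^{-c_k(x)}y).
$$
So the maps $\Phi_k(x,m)=(T')^{-m}\varphi_k(x,T^m\,\cdot)\in L^1(\lambda)$ satisfy the hypothesis of Lemma~\ref{lem01}. Let $S$ be the constant value of~$\Phi_0$. Taking $m=0$ and $m=1$ gives~\eqref{eqS}.

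In the case of automorphisms, we have $s_0\circ\widehat R_T-s_0=\gamma-\gamma'$, whence $\tilde y_0\circ\widehat R_T=(T')^{\gamma}\tilde y_0$. Write $\tilde y_0=\varphi_0(x,y_0)$ and define $\Phi_0$ by the same formula as before. Then $\Phi_0(\widehat R^*x,m+\gamma(x))=\Phi_0(x,m)$. By Lemma~\ref{lemcocycle}, $\Phi_0$ is constant, and~\eqref{eqS} follows again.

The measure $S_*\lambda$ is the distribution of $(T')^{s_0}y'_0$, so it is absolutely continuous. It is also $T'$-invariant. Since $T'$ is ergodic, $S_*\lambda=\lambda$. By symmetry, there is a map $S'$ with $T^{-s_0}y_0=S'y'_0$ and $S'T'=TS'$. Then
$$
S'Sy_0=S'(T')^{s_0}y'_0=T^{s_0}S'y'_0=y_0 .
$$
Thus $S$ is invertible, and $T$ is conjugate to~$T'$.

It remains to compute the entropy. Let $\alpha=(v_l,\kappa(y_0))$, with $\kappa$, $A$, and $\eta_k$ as in the proof of Lemma~\ref{lemtype}, and let $k\ge l$. Outside~$D_k$, the variables $\alpha\circ\widehat R_T^{\,j}$, $0\le j<N_k$, are determined by $\omega$, $v_k$, and~$\eta_k$. So their joint conditional entropy given $\omega$ is at most
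$$
\log\big(2q_k^3|A|^{k+1}\big)+2\delta_kN_k\log\big(|V_l||A|\big)=o(N_k).
$$
Hence $\widehat R_T$ has zero entropy relative to~$\widehat Q$. \qed

\section{Encoding filtrations by automorphisms}\label{sec5}

The reduction in the opposite direction passes through actions of amenable groups.

Consider the tree whose vertices of level $n\in\Z$ are the sequences $(a_n,a_{n+1},\dots)$ of nonnegative integers with finitely many nonzero terms. The parent of a vertex is obtained by deleting its first term. Let $\mathcal V$ be the set of vertices, and let $o_n$ be the zero vertex of level~$n$. A \emph{transposition} exchanges two children of one vertex, together with their subtrees, keeping all lower coordinates.

Let $\Lambda$ be the group generated by all transpositions. It is locally finite. Indeed, given finitely many transpositions, take a large $N$ and consider the finite subtree formed by $o_N$ and its descendants of levels at least $-N$ with all coordinates less than~$N$. The group generated by these transpositions preserves this subtree and acts on it faithfully. The shift of levels normalizes~$\Lambda$, so we also have the amenable group $\Lambda\rtimes\Z$. Both groups act on $Z=[0,1]^{\mathcal V}$.

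Let $\mu\in\Fil$. If $\mu$ represents a filtration, put $z_n=0$ for $n<0$ and let $G=\Lambda$. If it represents an exact endomorphism, extend $(z_n)$ to $n<0$ by stationarity and let $G=\Lambda\rtimes\Z$.

Define a random field $(z_a)_{a\in\mathcal V}$ as follows. The values at $o_N,o_{N+1},\dots$ are distributed as $(z_N,z_{N+1},\dots)$. The remaining values are chosen from the top down, conditionally independently. At a vertex of level~$n$ we use the conditional distribution of $z_n$ given $(z_{n+1},z_{n+2},\dots)$, evaluated at the values on its ancestors. The distribution $\tilde\mu$ of this field does not depend on~$N$. It follows that $\tilde\mu$ is $G$-invariant. The map $\mu\mapsto\tilde\mu$ is Borel, because conditional distributions can be chosen to be jointly Borel in the measure and the condition.

\begin{proposition}\label{protree}
The action of $G$ on $(Z,\tilde\mu)$ is ergodic. Two filtrations are isomorphic \textup(two endomorphisms are conjugate\textup) if and only if the corresponding actions of $G$ are conjugate.
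\end{proposition}

\begin{proof}
An isomorphism of filtrations is given by Borel formulas $z'_n=\psi_n(z_n,z_{n+1},\dots)$, and its inverse has the same form. For a conjugacy of endomorphisms, $\psi_n$ does not depend on~$n$. Such a change of variables takes the conditional distributions of $\mu$ used above to those of~$\mu'$. Apply these formulas at every vertex, to the values on this vertex and its ancestors. This gives a $G$-equivariant isomorphism from $\tilde\mu$ to~$\tilde\mu'$.

For the converse, put $\mathcal S_n=\sigma(z_{o_j}\colon j\ge n)$, and let $\Lambda_n$ be the stabilizer of $o_n$ in~$\Lambda$. We claim that $\mathcal S_n$ is the $\sigma$-algebra of $\Lambda_n$-invariant sets. Its sets are clearly invariant.

Given $\mathcal S_n$, the fields on the subtrees hanging from the ray $o_n,o_{n+1},\dots$ are independent. Let $u\in L^2$ depend on finitely many coordinates. Some $g\in\Lambda_n$ moves the finitely many subtrees involved to other ones. Then $u$ and $u\circ g$ are conditionally independent given $\mathcal S_n$, and
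$$
\|u-u\circ g\|_2=\sqrt2\,\|u-\E(u\mid\mathcal S_n)\|_2 .
$$
Approximating a $\Lambda_n$-invariant function by such functions~$u$ proves the claim.

Consequently, every $G$-invariant set lies in the trivial $\sigma$-algebra $\bigcap_n\mathcal S_n$, and every conjugacy of actions respects all the $\mathcal S_n$. The restriction of a conjugacy to $\mathcal S_0$ is therefore an isomorphism of the original filtrations. If $G=\Lambda\rtimes\Z$, it also commutes with the shift.
\end{proof}

Now let $G$ be any countably infinite amenable group. Fix a mixing automorphism $W$ of an atomless space $(Y,\nu)$ with minimal self-joinings; it exists by~\cite{Ru}. The latter property implies that every ergodic joining of $W$ with itself is either $\nu\times\nu$ or is carried by the graph of a power of~$W$.

The following fact is known (see~\cite{GS}); we include a short proof.

\begin{lemma}\label{lemherman}
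There is a Borel function $c\colon Y\to G$ such that the map $(y,g)\mapsto(Wy,c(y)g)$ is ergodic and conservative on $Y\times G$.
\end{lemma}

\begin{proof}
Enumerate $G$. Choose finite sets $L_k\subset G$ with $|L_k|\ge2$ such that $|aL_{k+1}\mathbin{\triangle}L_{k+1}|<|L_{k+1}|/k$ whenever $a\in g^{-1}L_1\cdots L_k$ and $g$ is among the first $k$ elements of~$G$. By Dye's theorem~\cite{Dy}, we may identify $Y$ with $\prod_kL_k$, carrying the product of uniform measures, so that the orbits of $W$ are the tail classes. If $y=(a_j)$ and $Wy=(a'_j)$, put $c(y)=(a'_1\cdots a'_k)(a_1\cdots a_k)^{-1}$ for any large~$k$.

Let $\Phi$ be an invariant function with values in $[0,1]$. For each~$k$, it is a function of $(a_j)_{j>k+1}$ and $g^{-1}a_1\cdots a_ka_{k+1}$. By the choice of $L_{k+1}$, for the first $k$ elements $g$ the conditional expectation $\E(\Phi(\cdot,g)\mid a_1,\dots,a_k)$ is within $1/k$ of one and the same constant. Hence $\Phi$ is constant. Finally, an invertible ergodic map of an atomless space is conservative.
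\end{proof}

For an action $\alpha$ of $G$ on a probability space $Z$, put $W_\alpha(y,z)=(Wy,\alpha_{c(y)}z)$.

\begin{proposition}\label{progroup}
Let $\alpha$ and $\alpha'$ be ergodic actions of $G$. Then $W_\alpha$ is ergodic, and it is conjugate to $W_{\alpha'}$ if and only if $\alpha$ is conjugate to~$\alpha'$.
\end{proposition}

\begin{proof}
If $u$ is a bounded $W_\alpha$-invariant function, then $(y,g)\mapsto u(y,\alpha_g\,\cdot)\in L^2(Z)$ is invariant under the map of Lemma~\ref{lemherman}. So $u$ is an $\alpha$-invariant function of~$z$, and hence a constant. It is also clear that conjugate actions give conjugate automorphisms.

Let $(y,z)\mapsto(\psi(y,z),\varphi_y(z))$ be a conjugacy from $W_\alpha$ to $W_{\alpha'}$. The distribution of $(y,\psi)$ is an ergodic self-joining of~$W$. Suppose that it is $\nu\times\nu$. Take $f\colon Y\to\{-1,1\}$ with zero mean, and consider the unit vectors $f_y=f(\psi(y,\cdot))\in L^2(Z)$. Choose a set $B\subset Y$ of positive measure on which they are less than $1$ apart. By Lemma~\ref{lemherman}, for a.e.\ $y\in B$ there are infinitely many $n>0$ such that $W^ny\in B$ and $c(W^{n-1}y)\cdots c(y)=1$. For such $n$ we have $\psi(W^ny,\cdot)=W^n\psi(y,\cdot)$. Since $\psi(y,\cdot)$ has distribution~$\nu$,
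$$
\frac12<\langle f_y,f_{W^ny}\rangle=\int f\cdot(f\circ W^n)\,d\nu .
$$
This contradicts the mixing of~$W$.

Thus $\psi(y,z)=W^jy$ for some $j$. Composing the conjugacy with $W_{\alpha'}^{-j}$, we may assume that $j=0$. Then the maps $\varphi_y$ are isomorphisms of measure spaces, and $\varphi_{Wy}\alpha_{c(y)}=\alpha'_{c(y)}\varphi_y$. So the function $(y,g)\mapsto(\alpha'_g)^{-1}\varphi_y\alpha_g$ is invariant under the map of Lemma~\ref{lemherman}. Its constant value is a conjugacy between $\alpha$ and~$\alpha'$.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}\label{sec6}

By Propositions~\ref{protree} and~\ref{progroup}, the automorphism $W_\alpha$ of $(Y\times Z,\nu\times\tilde\mu)$ is ergodic, and its conjugacy class is a complete invariant of the filtration, or of the endomorphism, represented by~$\mu$. Here the Borel space and the transformation are fixed, while the measure is atomless and is a Borel function of~$\mu$. Identify $Y\times Z$ with $[0,1]$ and change the variable by the distribution function of the measure. This gives a Borel map into~$\Erg$. Hence (b) and (e) reduce to~(a). Relations (c) and (d) are restrictions of~(b), and (f) is a restriction of~(a).

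For the opposite reductions we apply Theorem~\ref{thcode} with suitable bases. In Sec.~\ref{sec3}, the spaces $X$ and $\widehat X$ do not depend on~$T$, while $y_k$, $R_T$, and $\widehat R_T$ depend on $T$ continuously in measure. So $\F(T)$, $R_T$, and $\widehat R_T$ are represented by Borel functions of~$T$.

A locally finite ergodic filtration $\B$ of an atomless space is a base. Each of its finite fragments is a finite disjoint union of pieces, each piece being the product of a filtered finite probability space and an atomless space. Therefore a fragment does not change, up to isomorphism, when all its $\sigma$-algebras are enlarged by the same independent variable. By~\eqref{eqprod}, $\F(T)$ is finitely isomorphic to~$\B$. Thus (a) reduces to~(c).

Now let $Q$ be the one-sided Bernoulli shift with probabilities $(1/2,1/2)$. By Lemma~\ref{lempast} and the previous paragraph, $R_T$ is an exact dyadic endomorphism with past~$\F(T)$. If $T$ and $T'$ are conjugate, then so are $R_T$ and $R_{T'}$. If the latter are conjugate, then their pasts are isomorphic, and this in turn implies that $T$ and $T'$ are conjugate. Thus (a) reduces to (d) and to~(e).

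Finally, taking for $Q$ a one-sided Bernoulli shift of entropy~$h$, we see from Theorem~\ref{thcode}(2) that (a) reduces to~(f). \qed

\medskip

We conclude with two more consequences of Theorem~\ref{thcode}. A filtration is \emph{immersible} in $\F$ if it has a copy $\{\F'_n\}$ with $\F'_n\subset\F_n$ such that $\E(u\mid\F_n)=\E(u\mid\F'_n)$ for all $n$ and all bounded $\F'_0$-measurable functions~$u$.

\begin{corollary}
There are two nonisomorphic ergodic dyadic filtrations each of which is immersible in the other.
\end{corollary}

\begin{proof}
Take a dyadic base. If $p$ is a factor map from $T$ to $T'$, then replacing $y_k$ by $p(y_k)$ in~\eqref{eqdef} gives a copy of $\F(T')$. By~\eqref{eqprod}, it is immersed in~$\F(T)$. It remains to take two nonconjugate ergodic automorphisms that are factors of each other; they exist by~\cite{Ru}.
\end{proof}

Dubins, Feldman, Smorodinsky, and Tsirelson~\cite{DFST} showed that a continuous-time filtration need not be Brownian even if all its martingales are stochastic integrals with respect to one Brownian motion. Such filtrations can also encode any ergodic automorphism.

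\begin{corollary}
To every $T\in\Erg$ one can assign an increasing filtration $\{\mathcal G_t(T)\}_{0<t\le1}$ with the following properties. Its germ at zero is trivial, and all its square-integrable martingales are, up to constants, stochastic integrals with respect to one Brownian motion. Two of these filtrations are isomorphic if and only if the automorphisms are conjugate.
\end{corollary}

\begin{proof}
Let $\{\mathcal W_t\}$ be the filtration of a Brownian motion~$\beta$. Take the base $\B_n=\mathcal W_{2^{-n}}$ and put $\mathcal G_t(T)=\mathcal W_t\vee\sigma(v_k,y_k\colon2^{-n_k}\le t)$. Conjugate automorphisms give isomorphic filtrations. Since $\mathcal G_{2^{-n}}(T)=\F_n(T)$, Theorem~\ref{thcode} gives the converse and the triviality of the germ.

As in~\eqref{eqprod}, for $t\ge2^{-n_k}$ the $\sigma$-algebra $\mathcal G_t(T)$ is generated by $\mathcal W_t$ and the pair $(w_k,y_k)$, which is independent of~$\beta$. So It\^o's representation theorem applies to the increments of a martingale on $[2^{-n_k},1]$. It remains to let $k\to\infty$.
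\end{proof}

\end{document}
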